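\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\dual}[1]{{}^{\vee}#1}
\newcommand{\n}{\mathfrak{n}}

\title{Arthur packets at a real place and the cohomology of arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Real Arthur packets are expected to govern multiplicities in the discrete
automorphic spectrum. For classical groups this is known by comparison with
$\mathrm{GL}_N$. We prove it, for regular integral infinitesimal character, for
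every reductive group with discrete series at a real place, including the
exceptional groups. The local input is that the Adams-Johnson characters form a
basis of the stable combinations of unitary characters. We obtain equalities
between automorphic multiplicities on different real forms, and a criterion for
cohomology to be endoscopic. As an application, the first non-invariant
cohomology of a cocompact congruence lattice in $E_8$ is shown to come from
Hilbert modular forms, with an exact dimension formula.
\end{abstract}

\section{Introduction}

Let $G$ be a connected reductive group over a number field $F$, and let $v$ be a
real place of $F$. Arthur introduced his packets in order to describe the way in
which local representations occur in the discrete spectrum of $G$
(\cite{arthur89}). For $G(F_v)$ the packets have long been available. Adams and
Johnson constructed them for regular integral infinitesimal character
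(\cite{aj}), and Adams, Barbasch and Vogan constructed them in general
(\cite{abv}). The two constructions agree (\cite{arancibia}), and the packets
are now known to be unitary (\cite{aimv}). Both constructions are local, and
neither says anything about automorphic multiplicities.

For classical groups the missing link is supplied by twisted endoscopy. Arthur
defines packets by transfer to $\mathrm{GL}_N$ and proves that they describe the
discrete spectrum (\cite{arthurbook}). It then remains to identify his packets
with the earlier ones. This was done for the packets of Adams and Johnson in
\cite{amr}, with global consequences for inner forms in \cite{taibi}. Christie
and Mezo laid out a sheaf-theoretic approach to the general comparison
(\cite{cm}), which was completed in \cite{aam}. This route is closed to a group
such as $E_8$, which is not a twisted endoscopic group of any $\mathrm{GL}_N$.

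The purpose of this paper is to establish the link without $\mathrm{GL}_N$. We
assume that $G(F_v)$ has discrete series modulo its centre, and we work with a
regular integral infinitesimal character at $v$. This includes all the unitary
representations of $G(F_v)$ which have cohomology. Nothing is assumed at the
other places.

Our starting point is local. Each A-parameter $\psi$ of a quasisplit real group
has a stable character $\eta_\psi$, which is a signed sum over the packet
$\Pi_\psi$. We prove that, at regular integral infinitesimal character,
\begin{equation}\label{intro1}
\{\mbox{stable combinations of unitary characters}\}
=\bigoplus_\psi \C\,\eta_\psi
\end{equation}
(Theorem \ref{localthm}). Stability and unitarity are exactly the two properties
which the stable trace formula provides. An induction on endoscopic groups
therefore turns (\ref{intro1}) into a global statement. Let $M(\pi)$ be the
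multiplicity space of a representation $\pi$ of $G(F_v)$ in the discrete
spectrum. It is a representation of the adelic group $G(\A^v)$ away from $v$,
and its character takes the form
\begin{equation}\label{intro2}
\tr M(\pi)=\sum_{\psi:\ \pi\in\Pi_\psi}\ \sum_{s\in A_\psi}
\langle s_\psi s,\pi\rangle\, D_{\psi,s}
\end{equation}
(Theorem \ref{globalthm}). Here $A_\psi$ is the component group of $\psi$, and
$s_\psi$ is the image of $-1\in\mathrm{SL}_2$. The distribution $D_{\psi,s}$
does not depend on $\pi$, nor on the real form which carries $\pi$. It is a sum
of transfers from the endoscopic groups attached to $s$. This is the dependence
on $\pi$ that Arthur's multiplicity formula predicts.

Formula (\ref{intro2}) has consequences in which no packets are visible. Suppose
that $F\neq\mathbb{Q}$ is totally real. There are two forms of $E_8$ over $F$
which are noncompact only at $v$, and they have the same finite adelic points.
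A compact open subgroup thus defines cocompact lattices
$\Lambda\subset E_{8(-24)}$ and $\Lambda'\subset E_{8(8)}$. Let $X$ be the
compact dual of the symmetric space of $E_{8(-24)}$. Below degree $24$ the
cohomology of $\Lambda$ is that of $X$, and below degree $29$ the cohomology of
$\Lambda'$ likewise consists of invariant classes. We prove that the Betti
numbers satisfy
\[
b_{29}(\Lambda)=b_{29}(\Lambda').
\]
For principal congruence subgroups of level $\n$ prime to a fixed integer, we
prove that
\begin{equation}\label{intro3}
b_{24}(\Lambda)-b_{24}(X)+b_{29}(\Lambda)
=N(\n)^{-56}\,\frac{|E_8(\mathcal{O}_F/\n)|}{|H(\mathcal{O}_F/\n)|}\,
s_{30}(\n).
\end{equation}
The group $H$ is split of type $A_1\times E_7$, and $s_{30}(\n)$ is the
dimension of the space of Hilbert cusp forms on $\mathrm{PGL}_2$ of parallel
weight $30$ and principal level $\n$. The Hecke eigenvalues of the cohomology
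classes are determined by those of the cusp forms. There are similar results for
$H^5$ of Cayley hyperbolic manifolds, and for holomorphic $17$-forms on Shimura
varieties of type $E_7$.

The prototype of these applications is Rogawski's description of the first
cohomology of Picard modular surfaces (\cite{rogawski}). Analogues for orthogonal
groups are in \cite{bc} and \cite{bmm}. We borrow from Marshall and
Gerbelli-Gauthier the idea that the endoscopic group of $s_\psi$ controls the
size of the cohomology, as well as the use of congruence subgroups as test
functions (\cite{marshall}, \cite{gg}). All of these works rest on a
classification of the discrete spectrum. We know of no earlier result of this
kind for $F_4$, $E_6$, $E_7$ or $E_8$. Our global results rest instead on the
stabilization of the trace formula (\cite{stf}, \cite{mw}). The weighted
fundamental lemma which it requires is proved in \cite{cl} for split groups and
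in the recent preprint \cite{hd} in general.

Let us be clear about what is not proved. We construct neither global parameters
nor packets at the finite places. The packets in (\ref{intro2}) overlap, and we
do not show that each of them separately contributes a genuine, rather than
virtual, representation. Finally, (\ref{intro1}) is false at singular
infinitesimal character (\cite{bt}).

In Section \ref{recall} we collect the facts about packets and the trace formula
which we shall use. Section \ref{local} contains the proof of (\ref{intro1}) and
Section \ref{global} the proof of (\ref{intro2}). In Section \ref{sc} we make
(\ref{intro2}) explicit for simply connected groups, and deduce the equality of
multiplicities and the criterion for endoscopy. Section \ref{exc} treats the
exceptional groups.

\section{Recollections from Adams-Johnson and Arthur}\label{recall}

\subsection{Packets with regular integral infinitesimal character}

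In this subsection $G$ is a connected reductive group over $\R$ with an elliptic
maximal torus $T$, and $\Gamma=\mathrm{Gal}(\C/\R)$. We write $q(G)$ for the
number of positive noncompact roots of $T$. An infinitesimal character $\lambda$
is \emph{regular integral} if $\langle\lambda,\alpha^\vee\rangle$ is a non-zero
integer for every root $\alpha$. We fix such a $\lambda$.

A cocycle $x$ of $\Gamma$ in $T$ defines an inner form $G_x$. The
\emph{K-group} $\mathbf{G}$ is the disjoint union of inner forms of $G$, one for
each class in the image of $H^1(\R,G_{sc})\rightarrow H^1(\R,G)$. Transfer
factors are defined on all of $\mathbf{G}$, up to a single scalar (4
\cite{stf}, Part I). We put the discriminants into the orbital integrals and
take all transfer factors to have absolute value one. As usual, an endoscopic
group $G'$ may have to be replaced by a $z$-extension with a fixed central
character. We choose the accompanying L-embedding to be bounded, and continue to
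write $G'$.

Let $\psi:W_\R\times\mathrm{SL}_2\rightarrow{}^LG$ be an A-parameter with
infinitesimal character $\lambda$, and let $\dual{L}$ be the centralizer of
$\psi(\C^\times)$ in $\dual{G}$. On the roots of $\dual{L}$, the element
$2\lambda$ agrees with the neutral element of $\psi(\mathrm{SL}_2)$. As
$\lambda$ is regular integral, $\psi(\mathrm{SL}_2)$ is principal in
$\dual{L}$. Hence $\psi$ is a parameter of the kind studied in \cite{aj}. It
determines a parabolic subalgebra $\mathfrak{q}=\mathfrak{l}+\mathfrak{u}$, with
real Levi subgroup $L\supset T$, and a unitary character $\chi$ of each group
$L_x(\R)$. The centralizer of $\psi$ is $Z(\dual{L})^\Gamma$. We set
\[
A_\psi=Z(\dual{L})^\Gamma/Z(\dual{G})^\Gamma,
\]
which is a finite abelian group.

Let $\mathcal{E}_\psi$ be the image of $H^1(\R,T_{sc})$ in $H^1(\R,L)$, where
$T_{sc}$ is the preimage of $T$ in $G_{sc}$. Each $x\in\mathcal{E}_\psi$ defines
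a character $\langle x,\cdot\rangle$ of $A_\psi$ by Tate-Nakayama duality. It
also defines an irreducible unitary representation
$\pi(\psi,x)=A_{\mathfrak{q}}(\chi)$ of $G_x(\R)$, cohomologically induced from
$L_x(\R)$. These representations are pairwise inequivalent and make up the
packet $\Pi_\psi$. For $s\in A_\psi$ set
\[
\eta_\psi(s)=\sum_{x\in\mathcal{E}_\psi}(-1)^{q(L_x)}\langle x,s\rangle\,
\Theta_{\pi(\psi,x)} .
\]
Up to a sign independent of $x$, the factor $(-1)^{q(L_x)}$ equals
$\langle x,s_\psi\rangle$. When $G$ is quasisplit we write $\eta_\psi$ for the
restriction of $\pm\eta_\psi(1)$ to $G(\R)$. The sign is chosen so that the
terms with quasisplit $L_x$ have coefficient $1$.

We require four known facts. Accounts of the last three are given in 5
\cite{arthur89}, 9 \cite{kottwitz} and 3.2 \cite{taibi}.
\begin{enumerate}
\item[(P1)] Every irreducible unitary representation with infinitesimal
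character $\lambda$ belongs to some $\Pi_\psi$ (\cite{sr}).
\item[(P2)] The Langlands data of $\pi(\psi,x)$ live on a maximally split Cartan
subgroup of $L_x$. The positive roots for these data are the roots of
$\mathfrak{u}$, together with a positive system of $L_x$ which is compatible
with a minimal parabolic subgroup of $L_x$ (Theorem 6.16 \cite{vz}). If $G$ is
quasisplit, the representations $\pi(\psi,x)$ of $G(\R)$ with $L_x$ quasisplit
form the L-packet of the associated L-parameter $\phi_\psi$. The map
$\psi\mapsto\phi_\psi$ is injective.
\item[(P3)] If $G$ is quasisplit then $\eta_\psi$ is stable (Theorem 2.13
\cite{aj}).
\item[(P4)] Let $G'$ be an endoscopic group to which $T$ transfers, with
endoscopic element $s$. Let $\psi'$ be an A-parameter of $G'$ whose image $\psi$
has infinitesimal character $\lambda$. Then $s$ defines an element of $A_\psi$,
and there is a constant $c(G',\psi')$ of absolute value one such that
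\[
\eta_{\psi'}(f')=c(G',\psi')\ \eta_\psi(s)(f)
\]
for every test function $f$ on $\mathbf{G}(\R)$ with transfer $f'$ (Theorem 2.21
\cite{aj}, 3.2 \cite{taibi}).
\end{enumerate}

\subsection{The stable trace formula}

Now let $G$ be a connected reductive group over a number field $F$. We fix a
central induced torus containing the split part of the centre, and a unitary
automorphic character of it. All functions and representations are understood to
transform accordingly. The global K-group $\mathbf{G}$ of $G$ is the product of
the local ones (4 \cite{stf}, Part I). We fix a real place $v$ and use only
those components which agree with $G$ away from $v$. There is one for each
component of $\mathbf{G}(F_v)$, and they share the group $G(\A^v)$. Our test
functions are products $f=f_vf^v$ of functions in the Hecke algebras of
$\mathbf{G}(F_v)$ and $G(\A^v)$.

By a \emph{spectral datum} $\nu$ we mean an infinitesimal character $\nu_w$ for
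each archimedean place $w$, together with a family of Satake parameters defined
at almost all places. Let $I^G_\nu$ be the $\nu$-part of the discrete part of
the trace formula. Its stabilization is the identity
\begin{equation}\label{stab}
I^G_\nu(f)=\sum_{G'}\ \sum_{\nu'\mapsto\nu}\iota(G,G')\,S^{G'}_{\nu'}(f')
\end{equation}
(\cite{stf}; X.5 and X.8.1 \cite{mw} for the decomposition according to $\nu$).
The outer sum is over elliptic endoscopic data, and only finitely many terms are
non-zero for a given $f^v$. The linear forms $S^{G'}_{\nu'}$ are stable. For
quasisplit $G$, the restriction of (\ref{stab}) to the component $G$ is the
inductive definition of $S^G_\nu$.

For fixed $f^v$, both $I^G_\nu$ and $S^G_\nu$ are finite linear combinations of
irreducible characters in $f_v$, with infinitesimal character $\nu_v$. The
characters in $I^G_\nu$ are unitary, since they are constituents of
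representations unitarily induced from the discrete spectra of Levi subgroups.

A proper Levi subgroup contributes to $I^G_\nu$ only through representations
which are fixed by a non-trivial element of its relative Weyl group. There are
none if $\nu_v$ is regular (\emph{cf.} \cite{arthurL2}). In this case
\begin{equation}\label{disc}
I^G_\nu(f)=\sum_\pi \Theta_\pi(f_v)\ \tr M_\nu(\pi)(f^v).
\end{equation}
Here $\pi$ runs over the irreducible unitary representations of the components
of $\mathbf{G}(F_v)$. The space $M_\nu(\pi)$ is the multiplicity space of $\pi$
in the $\nu$-part of the discrete spectrum of the corresponding global group. It
is an admissible unitary representation of $G(\A^v)$.

\section{Stability and unitarity}\label{local}

In this section $G$ is a quasisplit real group with an elliptic maximal torus,
and $\lambda$ is regular integral. An L-parameter $\phi$ with infinitesimal
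character $\lambda$ determines a cuspidal Levi subgroup $M$ and an L-packet of
relative discrete series of $M(\R)$. Inducing these to $G(\R)$ gives the standard
representations of $\phi$. Let $\Theta_\phi$ be the sum of their characters.

The group $M$ is quasisplit, so its L-packet has a generic member. For such a
member, all the simple roots defined by the Harish-Chandra parameter are
noncompact (Theorem 6.2 \cite{vogan}). We choose one, and denote the Langlands
quotient of the resulting standard representation by $\pi_\phi$.

\begin{lem}\label{detect}
A stable virtual character with infinitesimal character $\lambda$ in which no
$\pi_\phi$ occurs is zero.
\end{lem}
\begin{proof}
Every stable virtual character is of the form $\sum c_\phi\Theta_\phi$ (18
\cite{abv}). If it is not zero, choose $\phi$ with $c_\phi\neq0$ whose Langlands
exponent has the greatest length. The constituents of a standard representation
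other than its Langlands quotient have strictly shorter exponents (IV.4.13
\cite{bw}). Therefore $\pi_\phi$ occurs with coefficient $c_\phi$.
\end{proof}

\begin{lem}\label{base}
The representation $\pi_\phi$ belongs to $\Pi_\psi$ if and only if
$\phi=\phi_\psi$.
\end{lem}
\begin{proof}
By (P2) it suffices to show that $\pi_\phi=\pi(\psi,x)$ forces $L_x$ to be
quasisplit. Suppose that $L_x$ is not quasisplit. Then the Levi factor of its
minimal parabolic subgroup is not a torus. The positive system of $L_x$ in (P2)
therefore has a simple root $\alpha$ which is imaginary and compact. Since
$\mathfrak{l}$ is the Levi factor of $\mathfrak{q}$, the root $\alpha$ is also
simple for $G$. In particular it is simple among the positive imaginary roots.
These are the positive roots of the relative discrete series in the Langlands
data of $\pi(\psi,x)$. The Langlands data are unique up to conjugacy, so this
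contradicts the choice of $\pi_\phi$.
\end{proof}

\begin{thm}\label{localthm}
The characters $\eta_\psi$ form a basis of the space of stable linear
combinations of irreducible unitary characters with infinitesimal character
$\lambda$. The coefficient of $\eta_\psi$ in such a combination is the
coefficient of $\pi_{\phi_\psi}$.
\end{thm}
\begin{proof}
The $\eta_\psi$ belong to the space by (P3). According to Lemma \ref{base}, the
coefficient of $\pi_\phi$ in $\eta_\psi$ is $1$ if $\phi=\phi_\psi$, and is $0$
otherwise. Hence the $\eta_\psi$ are linearly independent.

Let $\Theta$ belong to the space, let $a_\psi$ be the coefficient of
$\pi_{\phi_\psi}$ in $\Theta$, and set $\Theta_1=\Theta-\sum a_\psi\eta_\psi$.
If some $\pi_\phi$ occurs in $\Theta_1$ then it is unitary. By (P1) and Lemma
\ref{base} we then have $\phi=\phi_\psi$ for some $\psi$. But
$\pi_{\phi_\psi}$ has coefficient zero in $\Theta_1$. We conclude from Lemma
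\ref{detect} that $\Theta_1=0$.
\end{proof}

Thus $\eta_\psi$ is the only stable combination of unitary characters in which
$\pi_{\phi_\psi}$ occurs once and no other $\pi_\phi$ occurs. This
characterization mentions neither sheaves nor twisted characters.

\section{Packets in the discrete spectrum}\label{global}

We return to a group $G$ over $F$. From now on $G(F_v)$ has an elliptic maximal
torus $T$, and $\nu$ is a spectral datum for which $\lambda=\nu_v$ is regular
integral. If $\nu'\mapsto\nu$ in (\ref{stab}) then $\nu'_v$ is also regular
integral, since the coroots of $G'$ are coroots of $G$. However, $T$ need not
transfer to $G'(F_v)$. We begin by removing the groups to which it does not.

\begin{lem}\label{herm}
If $T$ does not transfer to $G'(F_v)$ then $S^{G'}_{\nu'}=0$ for every
$\nu'\mapsto\nu$.
\end{lem}
\begin{proof}
Represent an infinitesimal character of a real group by an element
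$\mu\in X^*(T_1)\otimes\C$, where $T_1$ is a maximal torus defined over $\R$.
Let $\sigma$ be the Galois action on $X^*(T_1)$. Call $\mu$ \emph{Hermitian} if
$-\sigma\bar\mu$ is conjugate to $\mu$ under the Weyl group. This does not
depend on $T_1$, and it holds for the infinitesimal character of a unitary
representation.

An infinitesimal character of an endoscopic group differs from its image by a
translation. This translation is fixed by the Weyl group of the endoscopic
group. It is also fixed by $\mu\mapsto-\sigma\bar\mu$, because the L-embedding
is bounded. So the image of a Hermitian infinitesimal character is Hermitian. By
induction on the number of roots, the definition (\ref{stab}) now shows that
$S^{G'}_{\nu'}\neq0$ only if $\nu'_v$ is Hermitian.

Suppose that $S^{G'}_{\nu'}\neq 0$. Take $T_1$ to be a fundamental maximal torus
of $G'(F_v)$, and transfer it to the quasisplit inner form of $G(F_v)$. We
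restrict all characters to $T_{1,sc}$, where $\lambda$ is real. We have just
seen that $-\sigma\lambda=w\lambda$ for some $w$ in the Weyl group of $G'$.
Since $G(F_v)$ has an elliptic torus, $-\sigma$ acts on $T_{1,sc}$ as an element
of the Weyl group of $G$. The regularity of $\lambda$ gives $-\sigma=w$. As
$T_1$ is fundamental, $-\sigma$ preserves a positive system of $G'$. Hence $w=1$
and $T_{1,sc}$ is anisotropic. This means that $T$ transfers to $G'(F_v)$.
\end{proof}

\begin{prop}\label{stableprop}
Suppose that $G$ is quasisplit. There are unique stable linear forms
$S^G_{\nu,\psi}$ on the Hecke algebra of $G(\A^v)$ such that
\[
S^G_\nu(f_vf^v)=\sum_\psi\eta_\psi(f_v)\,S^G_{\nu,\psi}(f^v).
\]
The sum is over the A-parameters of $G(F_v)$ with infinitesimal character
$\lambda$.
\end{prop}
\begin{proof}
We use induction on the number of roots of $G$. Fix $f^v$ and write
\[
S^G_\nu(f)=I^G_\nu(f)-\sum_{G'\neq G}\ \sum_{\nu'\mapsto\nu}
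\iota(G,G')\,S^{G'}_{\nu'}(f').
\]
By Lemma \ref{herm} we need only consider those $G'$ to which $T$ transfers.
The induction hypothesis applies to them, and expresses $S^{G'}_{\nu'}(f')$ as a
linear combination of the $\eta_{\psi'}(f'_v)$. By (P4), each of these is a
combination of unitary characters evaluated at $f_v$. The same is true of
$I^G_\nu(f)$. Consequently $f_v\mapsto S^G_\nu(f_vf^v)$ is a combination of
unitary characters. It is stable, so Theorem \ref{localthm} gives the expansion.
The coefficients are unique, and inherit stability from $S^G_\nu$, because the
$\eta_\psi$ are linearly independent.
\end{proof}

Now let $G$ be arbitrary. A triple $(G',\nu',\psi')$, in which $T$ transfers to
$G'(F_v)$ and $\psi'$ has infinitesimal character $\nu'_v$, determines a pair
$(\psi,s)$ as in (P4). Define
\begin{equation}\label{ddef}
D_{\psi,s}(f^v)=\sum_{(G',\nu',\psi')\mapsto(\psi,s)}
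\iota(G,G')\,c(G',\psi')\,S^{G'}_{\nu',\psi'}\big((f^v)'\big),
\end{equation}
where $\nu'\mapsto\nu$. Substituting Proposition \ref{stableprop} and (P4) into
(\ref{stab}), we find that
\[
I^G_\nu(f)=\sum_\psi\sum_{s\in A_\psi}\eta_\psi(s)(f_v)\,D_{\psi,s}(f^v).
\]
We compare this with (\ref{disc}), using the linear independence of characters
on $\mathbf{G}(F_v)$. The outcome is our main theorem.

\begin{thm}\label{globalthm}
Let $G$ be a connected reductive group over $F$ with an elliptic maximal torus
at the real place $v$. Let $\nu$ be a spectral datum with $\nu_v$ regular
integral. For every irreducible unitary representation $\pi$ of a component of
$\mathbf{G}(F_v)$ with infinitesimal character $\nu_v$, we have
\[
\tr M_\nu(\pi)=\sum_{(\psi,x):\ \pi(\psi,x)=\pi}(-1)^{q(L_x)}
\sum_{s\in A_\psi}\langle x,s\rangle\,D_{\psi,s}.
\]
The quasisplit inner form of $G$ contributes only to the distributions
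$D_{\psi,1}$, and it is the only endoscopic group which contributes to them.
\end{thm}

The last assertion holds because an endoscopic datum has a central endoscopic
element exactly when it is the datum of the quasisplit inner form.

\section{Multiplicities for simply connected groups}\label{sc}

Assume that $G$ is semisimple and simply connected. Write $X^*$ and $X_*$ for
the character and cocharacter lattices of $T$. Then
\[
H^1(\R,T)=X_*/2X_*,\qquad (\dual{T})^\Gamma=X^*/2X^*,\qquad
\langle x,s\rangle=(-1)^{s(x)}.
\]
Twisting by $x$ changes a root $\alpha$ from compact to noncompact, or the
reverse, exactly when $\alpha(x)$ is odd.

Represent $\lambda$ by an element of $X^*$. Let $\Delta$ be the simple roots for
which it is dominant, and set
$\Delta_\lambda=\{\alpha\in\Delta:\langle\lambda,\alpha^\vee\rangle=1\}$. The
groups $L_x(\R)$ are connected, so $\chi$ is determined by its differential
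$\lambda-\rho$. The parameters $\psi$ therefore correspond to the subsets
$J\subset\Delta_\lambda$, with $J$ the set of simple roots of $L=L_J$. We replace
$\psi$ by $J$ in our notation. The group $A_J$ is
\[
A_J=\{s\in X^*/2X^*:\ \langle s,\alpha^\vee\rangle\mbox{ is even for all }
\alpha\in J\},
\]
and $s_J$ is the sum $2\rho_J$ of the positive roots of $L_J$. The fundamental
weights attached to $\Delta-J$ are a basis of $A_J$. Hence every character of
$A_J$ is of the form $\langle x,\cdot\rangle$.

\subsection{Equality of multiplicities}

To use Theorem \ref{globalthm} we must know how the packets overlap. Call the
pair $(J,x)$ \emph{reduced} if every connected component of $J$ contains a root
which is noncompact in $G_x$. The next lemma is familiar from the theory of
\cite{vz}.

\begin{lem}\label{overlap}
Deleting from $J$ a component which consists of compact roots does not change
$\pi(J,x)$. If $(J,x)$ and $(J_1,x_1)$ are reduced, then
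$\pi(J,x)=\pi(J_1,x_1)$ if and only if $J=J_1$ and $x$, $x_1$ have the same
image in $H^1(\R,L_J)$.
\end{lem}
\begin{proof}
Let $K$ be the complexified maximal compact subgroup of $G_x(\R)$. Under
Beilinson-Bernstein localization, $\pi(J,x)$ is the module attached to a smooth
closed subvariety $Y(J,x)$ of the flag variety. This subvariety is the preimage
of the closed $K$-orbit of $\mathfrak{q}_J$. The module and the subvariety
determine each other. The simple factor of $L_J$ given by a compact component
lies in $K$, so deleting this component does not change $Y(J,x)$.

Suppose that the two pairs are reduced and that $Y(J,x)=Y(J_1,x_1)$. The Borel
subalgebra $\mathfrak{b}$ attached to $x_1$ lies in $Y(J,x)$, so a $K$-conjugate
of it is contained in $\mathfrak{q}_J$. This says that $x$ and $x_1$ have the
same image in $H^1(\R,L_J)$, and we may take $x=x_1$. Comparing tangent spaces
at $\mathfrak{b}$ gives
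$\mathfrak{k}+\mathfrak{q}_J=\mathfrak{k}+\mathfrak{q}_{J_1}$. Thus $L_J$ and
$L_{J_1}$ have the same noncompact roots. For a reduced pair the noncompact
roots span the same space as $J$, so $J=J_1$. The converse is clear.
\end{proof}

\begin{definition}
Let $\pi=\pi(J,x)$ with $(J,x)$ reduced. We call $J$ the \emph{type} of $\pi$,
and write $\kappa_\pi$ for the character $\langle x,\cdot\rangle$ of $A_J$.
\end{definition}

By Lemma \ref{overlap}, the packets containing $\pi$ are those of the sets
$J\cup\Sigma$, where $\Sigma\subset\Delta_\lambda-J$ is orthogonal to $J$ and
consists of compact roots. Let $\mathcal{S}(\pi)$ be the collection of these
sets $\Sigma$, the empty set included. Adjoining $\Sigma$ does not change
$q(L_x)$. Theorem \ref{globalthm} therefore reads
\begin{equation}\label{explicit}
\tr M_\nu(\pi)=\epsilon_J\sum_{\Sigma\in\mathcal{S}(\pi)}\
\sum_{s\in A_{J\cup\Sigma}}\kappa_\pi(s_J+s)\,D_{J\cup\Sigma,s},
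\end{equation}
where the sign $\epsilon_J$ depends only on $J$.

A root $\beta$ which is orthogonal to $J$ defines an element of $A_J$, and
$\kappa_\pi(\beta)$ decides whether $\beta$ is compact. So $\mathcal{S}(\pi)$,
and with it the right-hand side of (\ref{explicit}), depends only on $J$ and
$\kappa_\pi$. Admissible unitary representations are determined by their
characters. We have proved the following theorem.

\begin{thm}\label{equalthm}
Suppose that $\pi$ and $\pi'$ have infinitesimal character $\lambda$, are of the
same type, and satisfy $\kappa_\pi=\kappa_{\pi'}$. Then $M_\nu(\pi)$ and
$M_\nu(\pi')$ are isomorphic representations of $G(\A^v)$. The representations
$\pi$ and $\pi'$ may belong to different components of $\mathbf{G}(F_v)$.
\end{thm}

\subsection{A criterion for endoscopy}

Call a spectral datum \emph{endoscopic} if it is the image of the spectral datum
of a discrete automorphic representation of a group $G_r$, where
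$G=G_0,G_1,\ldots,G_r$ is a chain with $r\geq1$, and each $G_{i+1}$ is a proper
elliptic endoscopic group of $G_i$.

Let $B_J$ be the subgroup of $A_J$ generated by the roots
$\beta\in\Delta_\lambda$ which are orthogonal to $J-\{\beta\}$. These are the
components of $J$ of rank one, and the roots of $\Delta_\lambda-J$ which are
orthogonal to $J$.

\begin{lem}\label{realize}
Let $\pi$ have type $J$, and let $\kappa$ be a character of $A_J$ which agrees
with $\kappa_\pi$ on $B_J$. Then there is a representation $\pi_\kappa$ of type
$J$ whose character is $\kappa$. Moreover
$\mathcal{S}(\pi_\kappa)=\mathcal{S}(\pi)$.
\end{lem}
\begin{proof}
Choose $x$ with $\langle x,\cdot\rangle=\kappa$. The compactness of a generator
of $B_J$ is decided by the value of $\kappa$ on it. So the components of $J$ of
rank one are noncompact for $x$, as they are for $\pi$. The same remark gives
the final assertion.

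Suppose that a component of rank at least two is compact for $x$. It contains
simple roots $\alpha,\alpha_1$ with $\langle\alpha_1,\alpha^\vee\rangle=-1$.
Replacing $x$ by $x+\alpha^\vee$ makes $\alpha_1$ noncompact. It changes neither
$\kappa$ nor the other components. After finitely many such steps $(J,x)$ is
reduced.
\end{proof}

\begin{thm}\label{endothm}
Suppose that $s_J\notin B_J$. Then every discrete automorphic representation
whose component at $v$ has type $J$ has an endoscopic spectral datum.
\end{thm}
\begin{proof}
Suppose that $\pi$ has type $J$ and $M_\nu(\pi)\neq0$. Let $\mathcal{K}$ be the
set of characters $\kappa$ in Lemma \ref{realize}. We add the identities
(\ref{explicit}) for the representations $\pi_\kappa$, taking $\pi$ itself for
$\kappa=\kappa_\pi$. The orthogonality of characters gives
\begin{equation}\label{sum}
\sum_{\kappa\in\mathcal{K}}\tr M_\nu(\pi_\kappa)
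=\epsilon_J|\mathcal{K}|\sum_{\Sigma\in\mathcal{S}(\pi)}\
\sum_{s\in A_{J\cup\Sigma}\cap(s_J+B_J)}
\kappa_\pi(s_J+s)\,D_{J\cup\Sigma,s}.
\end{equation}
The left-hand side is the character of a non-zero representation, so it is not
zero. By hypothesis, every $s$ on the right is non-trivial. Hence
$S^{G'}_{\nu'}\neq0$ for some proper endoscopic group $G'$ and some
$\nu'\mapsto\nu$.

If $I^{G'}_{\nu'}\neq0$, then by (\ref{disc}) there is a discrete automorphic
representation of $G'$ with datum $\nu'$. Otherwise (\ref{stab}) shows that
$S^{G''}_{\nu''}\neq0$ for a proper endoscopic group $G''$ of $G'$, and we repeat
the argument. The number of roots decreases at each step.
\end{proof}

\begin{exmp}
In types $E_8$ and $F_4$ the simple roots are a basis of $X^*/2X^*$. The
hypothesis of Theorem \ref{endothm} then says that $J$ has a component of rank
at least two whose half-sum of positive roots is not in its root lattice. In
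$E_8$ such components are those of types $A_3$, $A_5$, $A_7$, $D_6$, $D_7$ and
$E_7$. In $F_4$ they are those of types $B_2$ and $B_3$.
\end{exmp}

\section{Modular forms and the cohomology of exceptional groups}\label{exc}

In this section $G$ is simply connected of type $F_4$, $E_6$, $E_7$ or $E_8$,
with an elliptic torus at $v$. We shall evaluate (\ref{sum}) for one family of
representations.

Let $\gamma$ be the highest short root, all roots being regarded as short in
type $E$. It is the fundamental weight of a simple root $\beta$. Set
$J=\Delta-\{\beta\}$, which has type $B_3$, $A_5$, $D_6$ or $E_7$ respectively.
The Coxeter number $h$ is $12$, $12$, $18$ or $30$. The condition
$J\subset\Delta_\lambda$ means that $\lambda=\rho+m\gamma$ for an integer
$m\geq0$. We assume this, and put $k=h+2m$. Since
$\langle\rho,\gamma^\vee\rangle=h-1$, we have
\begin{equation}\label{rhoJ}
2\rho_J=2\rho-(h-1)\gamma,\qquad \lambda=\rho_J+\tfrac{k-1}{2}\,\gamma .
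\end{equation}
So $A_J$ has order two and is generated by $s_J=\gamma(-1)\in\dual{T}$. The
group $B_J$ is trivial, and $\mathcal{S}(\pi)=\{\emptyset\}$ for every $\pi$ of
type $J$. The character $\kappa_\pi$ records the parity of $q(L_x)$, and both
parities occur by the proof of Lemma \ref{realize}. Theorem \ref{equalthm} thus
gives just two multiplicity spaces for the representations of type $J$. We write
$M^+_\nu$ for the one with $q(L_x)$ even and $M^-_\nu$ for the one with $q(L_x)$
odd.

Let $\dual{H}$ be the centralizer of $s_J$ in the adjoint group $\dual{G}$. Its
roots are the coroots of $L_J$ together with $\pm\gamma^\vee$, and its centre is
$\{1,s_J\}$. It is connected. Indeed, its component group is the stabilizer of
the node $\beta$ in the action of the fundamental group of $\dual{G}$ on the
extended Dynkin diagram, and this stabilizer is trivial. The Galois action fixes
$s_J$ and a pinning of $\dual{H}$. Consequently there is exactly one endoscopic
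datum with element $s_J$. Its group $H$ is quasisplit, with
${}^LH=\dual{H}\rtimes W_F\subset{}^LG$ and $\iota(G,H)=1/2$.

The roots in $J$ generate a simply connected normal subgroup $N\subset H$. The
characters of the maximal torus which are orthogonal to $J$ form the lattice
$\mathbb{Z}\gamma$. We therefore have an exact sequence
\[
1\rightarrow N\rightarrow H\rightarrow\mathrm{PGL}_2\rightarrow1 .
\]
The cocharacter $\beta^\vee$ is defined over $F$ and satisfies
$\langle\gamma,\beta^\vee\rangle=1$. It follows that the last map is surjective
on $F$-points, on local points and on adelic points. We use it to regard
representations of $\mathrm{PGL}_2$ as representations of $H$. Let $\delta_k$ be
the discrete series representation of $\mathrm{PGL}_2(\R)$ of weight $k$.

\begin{thm}\label{liftthm}
There is a constant $c$ of absolute value one, independent of $\nu$, such that
\begin{equation}\label{lift}
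\tr(M^+_\nu\oplus M^-_\nu)(f^v)=c\sum_\tau\tr\tau^v\big((f^v)'\big).
\end{equation}
The sum is over the cuspidal representations $\tau$ of $\mathrm{PGL}_2(\A)$ with
$\tau_v=\delta_k$ whose spectral datum on $H$ maps to $\nu$.

In particular, suppose that a discrete automorphic representation of $G$ has a
component of type $J$ at $v$. Then there is such a $\tau$ for which its Satake
parameter at almost every place $w$ is
$t(\tau_w)\,q_w^{\rho_J}\rtimes\mathrm{Frob}_w$. Here $q_w$ is the order of the
residue field, and $t(\tau_w)$ is the Satake parameter of $\tau_w$, placed in
the subgroup $\mathrm{SL}_2\subset\dual{G}$ of the root $\gamma^\vee$.
\end{thm}
\begin{proof}
By (\ref{sum}), the left-hand side of (\ref{lift}) is $\pm2D_{J,s_J}(f^v)$. The
only endoscopic group in (\ref{ddef}) is $H$. The only parameter $\psi'$ is
$\psi_J$ itself, regarded as a parameter of $H$, because $\dual{H}$ is the whole
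centralizer of $s_J$. Since $\iota(G,H)=1/2$, the left-hand side equals
\[
\pm c(H,\psi')\sum_{\nu'}S^H_{\nu',\psi'}\big((f^v)'\big),
\]
where $\nu'\mapsto\nu$ and $\nu'_v$ is the infinitesimal character of $\psi'$.

Each Levi subgroup $L_x$ attached to $\psi'$ in $H(F_v)$ contains the normal
subgroup $N$, and its character $\chi$ is trivial on $N(F_v)$. So the members of
the packet of $\psi'$ on $H(F_v)$ are pulled back from discrete series of
$\mathrm{PGL}_2(\R)$. By (\ref{rhoJ}) this packet is $\{\delta_k\}$. In the
notation of Section \ref{local} we thus have $\delta_k=\pi_{\phi_{\psi'}}$. Lemma
\ref{base} shows that $\delta_k$ lies in no other packet. The group $A_{\psi'}$
is trivial, since the centralizer $\{1,s_J\}$ of $\psi'$ is the centre of
$\dual{H}$. Theorem \ref{globalthm} for the group $H$ now says that
$S^H_{\nu',\psi'}$ is the character of the multiplicity space of $\delta_k$ in
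the $\nu'$-part of the discrete spectrum of $H$.

An automorphic form on $H$ which is $\delta_k$-isotypic at $v$ is right
invariant under $N(F_v)$. As $N$ is normal, it is left invariant under
$N(F)N(F_v)$. The group $N$ is quasisplit and simply connected, so $N(F)N(F_v)$
is dense in $N(\A)$ by strong approximation. The form is therefore pulled back
from $\mathrm{PGL}_2(F)\backslash\mathrm{PGL}_2(\A)$. The discrete automorphic
representations of $\mathrm{PGL}_2$ with component $\delta_k$ are cuspidal and
occur with multiplicity one. This proves (\ref{lift}). The last assertion
follows because the trivial representation of $N$ contributes $q_w^{\rho_J}$ to
the Satake parameter.
\end{proof}

We now take $\lambda=\rho$ and turn to cohomology. The
$(\mathfrak{g},K)$-cohomology of $\pi(J_1,x)$ is the cohomology of the compact
dual symmetric space of $L_x$, shifted up by
\[
R=q(G_x)-q(L_x)
\]
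(Theorem 3.3 \cite{vz}). It has dimension one in degree $R$, and it vanishes
outside the degrees $R,R+2,R+4,\ldots$.

\begin{exmp}
Suppose that $G(F_v)$ is the Hermitian form of $E_7$, so that $q(G)=27$. A
representation which contributes holomorphic forms can be written as
$\pi(J_1,x)$, where exactly one simple root is noncompact, and the forms have
degree $R$. Apart from $\Delta$, a connected set $J_1$ containing the noncompact
root is either of type $A_j$ with $q(L_x)=j\leq6$, or is $J$ with $q(L_x)=10$.
The lowest positive degree of a holomorphic form is therefore $17$, and it
arises only from type $J$. By Theorem \ref{liftthm}, the Hecke eigenvalues of
square-integrable holomorphic $17$-forms come from cusp forms on
$\mathrm{PGL}_2$ of weight $18$ at $v$.
\end{exmp}

For the remainder of the section, $G$ has type $E_8$ or $F_4$. The field
$F\neq\mathbb{Q}$ is totally real, and $G$ is compact at every real place other
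than $v$. The K-group then contains two groups which are noncompact at $v$. A
compact open subgroup $U$ of the finite adelic group defines a cocompact lattice
in each. We denote these by
\[
\Lambda\subset E_{8(-24)},\ \ \Lambda'\subset E_{8(8)}
\qquad\mbox{or}\qquad
\Lambda\subset F_{4(-20)},\ \ \Lambda'\subset F_{4(4)} .
\]
The values of $q$ for these four real groups are $56$, $64$, $8$ and $14$. Let
$X$ and $X'$ be the compact dual symmetric spaces.

Let $m^\pm(U)$ be the dimension of the space of vectors in
$\bigoplus_\nu M^\pm_\nu$ which are fixed by $U$ and by the compact groups
$G(F_w)$. By strong approximation, this is the multiplicity of a representation
of type $J$, of the given parity, in the spectrum of the corresponding lattice.

The group $G$ is split at every finite place. We may therefore identify its
finite adelic points with those of the Chevalley group, and define the principal
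congruence subgroup $U(\n)$ for an ideal $\n\subset\mathcal{O}_F$. Set
\[
s_h(\n)=\sum_\tau\dim\tau_{\mathrm{fin}}^{U_2(\n)},
\]
where $U_2(\n)$ is the principal congruence subgroup of $\mathrm{PGL}_2$, and
$\tau$ runs over the cuspidal representations with component $\delta_h$ at every
real place. Finally, put $d=(\dim G-\dim H)/2$. This is $56$ for $E_8$ and $14$
for $F_4$.

\begin{cor}\label{betti}
In type $E_8$ we have
\[
b_{24}(\Lambda)-b_{24}(X)=b_{32}(\Lambda')-b_{32}(X')=m^+(U),\qquad
b_{29}(\Lambda)=b_{29}(\Lambda')=m^-(U).
\]
In type $F_4$ we have $b_5(\Lambda)=b_9(\Lambda')=m^-(U)$. In both types, if
$U=U(\n)$ and $\n$ is prime to a fixed integer, then
\begin{equation}\label{dimension}
m^+(U)+m^-(U)=N(\n)^{-d}\,
\frac{|G(\mathcal{O}_F/\n)|}{|H(\mathcal{O}_F/\n)|}\ s_h(\n).
\end{equation}
\end{cor}
\begin{proof}
We first count the representations of type $J$. The fibre of
$H^1(\R,T)\rightarrow H^1(\R,L_J)$ through $x$ has as many elements as there are
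discrete series in an L-packet of $L_x(\R)$. These numbers are as follows.
\[
\begin{array}{c|cccc}
\mbox{type } E_8:\ L_x & \mbox{compact} & E_{7(-5)} & E_{7(-25)} & E_{7(7)}\\
\hline
q(L_x) & 0 & 32 & 27 & 35\\
\mbox{fibre} & 1 & 63 & 56 & 72
\end{array}
\]
\[
\begin{array}{c|cccc}
\mbox{type } F_4:\ L_x & \mbox{compact} & \mathrm{Spin}(4,3) &
\mathrm{Spin}(6,1) & \mathrm{Spin}(5,2)\\
\hline
q(L_x) & 0 & 6 & 3 & 5\\
\mbox{fibre} & 1 & 6 & 2 & 6
\end{array}
\]
The simple roots are a basis of $X^*/2X^*$. So each assignment of compact and
noncompact roots to $J$ arises from exactly two elements $x$. In particular all
four forms occur, and the compact one occurs twice. The parity of $q(L_x)$
divides $H^1(\R,T)$ into two halves. These must decompose into fibres as
\[
128=1+1+63+63=56+72\quad(E_8),\qquad 8=1+1+6=2+6\quad(F_4).
\]
The fibres of $H^1(\R,T)\rightarrow H^1(\R,G)$ are unions of these. Their sizes
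are $1$, $120$, $135$ for the compact form, $E_{8(-24)}$ and $E_{8(8)}$. They
are $1$, $3$, $12$ for the compact form, $F_{4(-20)}$ and $F_{4(4)}$. The only
possibilities are
\[
120=1+63+56,\qquad 135=63+72,\qquad 3=1+2,\qquad 12=6+6 .
\]
Thus $E_{8(-24)}$ has exactly two representations of type $J$, with $R=24$ and
$R=29$. The group $E_{8(8)}$ has two, with $R=32$ and $R=29$. The group
$F_{4(-20)}$ has one, with $R=5$. The group $F_{4(4)}$ has two, with $R=8$ and
$R=9$.

Next we exclude the other types. The trivial representation contributes the
cohomology of the compact dual, which lies in even degrees. In $E_8$, a proper
subset $J_1\neq J$ of $\Delta$ has rank at most $7$ and at most $42$ positive
roots. So $q(L_x)\leq(42+7)/2$, which gives $R\geq32$ for $E_{8(-24)}$ and
$R\geq40$ for $E_{8(8)}$. In $F_4$, type $C_3$ has $q(L_x)$ even and contributes
only to even degrees. The remaining types have $q(L_x)\leq3$, so $R\geq11$ for
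$F_{4(4)}$. For $F_{4(-20)}$ they have $q(L_x)\leq2$, since $L_x$ has real rank
at most one, and so $R\geq6$. The formulas for the Betti numbers now follow from
Matsushima's formula (VII \cite{bw}).

To prove (\ref{dimension}) we sum (\ref{lift}) over the $\nu$ with $\nu_w=\rho$
at every real place. At a real place $w\neq v$ we take $f_w$ to be the
probability Haar measure of the compact group $G(F_w)$. The infinitesimal
character of $\tau_w$ on $H$ has the form $\rho_J+t\gamma/2$, and it must be
conjugate to $\rho$. Comparing lengths in (\ref{rhoJ}) gives $t=\pm(h-1)$. Since
$\tau_w$ is unitary, it equals $\delta_h$. The packet of $\psi_J$ has exactly one
member on the compact form, namely the trivial representation. By (P4), the
number $\tr\delta_h(f'_w)$ has absolute value one.

At the finite places we take the probability Haar measure of $U(\n)$. Give the
hyperspecial subgroups volume one. The characteristic function of $U(\n)$
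transfers to $N(\n)^{-d}$ times that of the principal congruence subgroup
$U_H(\n)$, up to a constant of absolute value one. Away from $\n$ this is the
fundamental lemma (\cite{ngo}, \cite{hales}). At the primes dividing $\n$ it is
Theorem 3.2.3 \cite{ferrari}, which applies outside a fixed finite set of
primes. So our measure transfers to the probability Haar measure of $U_H(\n)$,
multiplied by a constant of absolute value
\[
N(\n)^{-d}\,|G(\mathcal{O}_F/\n)|\,/\,|H(\mathcal{O}_F/\n)| .
\]
The image of $U_H(\n)$ in $\mathrm{PGL}_2$ is $U_2(\n)$. We obtain
(\ref{dimension}) up to a factor of absolute value one. Both sides are
non-negative, so they are equal.
\end{proof}

In type $E_8$, Corollary \ref{betti} contains (\ref{intro3}). The dimension
$s_h(\n)$ has order of growth $N(\n)^3$, so the right-hand side of
(\ref{dimension}) has order of growth $N(\n)^{d+3}$. For $E_8$ this is
$N(\n)^{59}$, whereas the covolume grows like $N(\n)^{248}$. For Cayley
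hyperbolic manifolds it gives $b_5(\Lambda)\ll N(\n)^{17}$, against a volume of
order $N(\n)^{52}$.

Theorem \ref{liftthm} determines the sum of $M^+_\nu$ and $M^-_\nu$. Their
difference is, up to sign, the stable term $2D_{J,1}$, which our method does not
evaluate. Arthur's conjecture predicts that it involves the root number of
$\tau$.

\begin{thebibliography}{99}

\bibitem{aam} J. Adams, N. Arancibia Robert and P. Mezo, \emph{Equivalent
definitions of Arthur packets for real classical groups}, Mem. Amer. Math. Soc.
300 (2024).

\bibitem{abv} J. Adams, D. Barbasch and D. Vogan, \emph{The Langlands
classification and irreducible characters for real reductive groups}, Progr.
Math. 104, Birkh\"auser, 1992.

\bibitem{aimv} J. Adams, A. Ionov, L. Mason-Brown and D. Vogan, The unitarity of
Arthur packets for real reductive groups, arXiv:2606.01609.

\bibitem{aj} J. Adams and J. Johnson, Endoscopic groups and packets of
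nontempered representations, Compositio Math. 64 (1987).

\bibitem{arancibia} N. Arancibia, Characteristic cycles, micro local packets and
packets with cohomology, arXiv:1906.09214.

\bibitem{amr} N. Arancibia, C. Moeglin and D. Renard, Paquets d'Arthur des
groupes classiques et unitaires, Ann. Fac. Sci. Toulouse Math. 27 (2018).

\bibitem{arthur89} J. Arthur, Unipotent automorphic representations:
conjectures, Ast\'erisque 171--172 (1989).

\bibitem{arthurL2} J. Arthur, The $L^2$-Lefschetz numbers of Hecke operators,
Invent. Math. 97 (1989).

\bibitem{stf} J. Arthur, A stable trace formula I, J. Inst. Math. Jussieu 1
(2002); II, Invent. Math. 143 (2001); III, Ann. of Math. 158 (2003).

\bibitem{arthurbook} J. Arthur, \emph{The endoscopic classification of
representations: orthogonal and symplectic groups}, Amer. Math. Soc. Colloq.
Publ. 61, 2013.

\bibitem{bt} D. Barbasch and P. Trapa, Stable combinations of special unipotent
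representations, arXiv:1010.6297.

\bibitem{bc} N. Bergeron and L. Clozel, Quelques cons\'equences des travaux
d'Arthur pour le spectre et la topologie des vari\'et\'es hyperboliques, Invent.
Math. 192 (2013).

\bibitem{bmm} N. Bergeron, J. Millson and C. Moeglin, Hodge type theorems for
arithmetic manifolds associated to orthogonal groups, arXiv:1110.3049.

\bibitem{bw} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete
subgroups, and representations of reductive groups}, second edition, Amer. Math.
Soc., 2000.

\bibitem{cl} P.-H. Chaudouard and G. Laumon, Le lemme fondamental pond\'er\'e I,
Compos. Math. 146 (2010); II, Ann. of Math. 176 (2012).

\bibitem{cm} A. Christie and P. Mezo, Twisted endoscopy from a sheaf-theoretic
perspective, arXiv preprint, 2016.

\bibitem{ferrari} A. Ferrari, Th\'eor\`eme de l'indice et formule des traces,
Manuscripta Math. 124 (2007).

\bibitem{gg} M. Gerbelli-Gauthier, Limit multiplicity for unitary groups and the
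stable trace formula, arXiv:2105.09834.

\bibitem{hales} T. Hales, On the fundamental lemma for standard endoscopy:
reduction to unit elements, Canad. J. Math. 47 (1995).

\bibitem{hd} C. Halleck-Dub\'e, The weighted fundamental lemma for non-split
groups, arXiv:2611.26750.

\bibitem{kottwitz} R. Kottwitz, Shimura varieties and $\lambda$-adic
representations, in \emph{Automorphic forms, Shimura varieties, and
$L$-functions, Vol. I}, Academic Press, 1990.

\bibitem{marshall} S. Marshall, Endoscopy and cohomology growth on $U(3)$,
Compos. Math. 150 (2014).

\bibitem{mw} C. Moeglin and J.-L. Waldspurger, \emph{Stabilisation de la formule
des traces tordue}, Progr. Math. 316--317, Birkh\"auser, 2016.

\bibitem{ngo} B. C. Ng\^o, Le lemme fondamental pour les alg\`ebres de Lie,
Publ. Math. IH\'ES 111 (2010).

\bibitem{rogawski} J. Rogawski, \emph{Automorphic representations of unitary
groups in three variables}, Ann. of Math. Stud. 123, 1990.

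\bibitem{sr} S. Salamanca-Riba, On the unitary dual of real reductive Lie groups
and the $A_{\mathfrak{q}}(\lambda)$ modules: the strongly regular case, Duke
Math. J. 96 (1999).

\bibitem{taibi} O. Ta\"ibi, Arthur's multiplicity formula for certain inner
forms of special orthogonal and symplectic groups, J. Eur. Math. Soc. 21 (2019).

\bibitem{vogan} D. Vogan, Gelfand-Kirillov dimension for Harish-Chandra modules,
Invent. Math. 48 (1978).

\bibitem{vz} D. Vogan and G. Zuckerman, Unitary representations with nonzero
cohomology, Compositio Math. 53 (1984).

\end{thebibliography}

\end{document}
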